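\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\seq{\subseteq}
\def\inv{^{-1}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\B{\mathbb{B}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eq{\operatorname{eq}}
\def\block{\operatorname{block}}
\def\Stab{\operatorname{Stab}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}
\def\sd{\operatorname{sd}}
\def\HS{\mathrm{HS}}
\newcommand{\fn}[1]{\|#1\|_{\gamma_2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\claim}{\hfill$\dashv_{\text{\scriptsize{claim}}}$}

\title{Integer matrices with bounded factorization norm}
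\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integer matrices of factorization norm at most $\gamma$, by means of objects resembling the wide types used by Conant and Pillay \cite{CP} for sets of bounded VC-dimension. We show that such a matrix can be computed with $O(\gamma^2\log^2\gamma)$ equality queries, and that $\lfloor\gamma^2\rfloor$ queries may be needed (see Theorem \ref{thm:main}). The previous upper bound was $2^{O(\gamma^4)}$. The proof also lowers the exponent from $\gamma^4$ to $\gamma^2\log^2\gamma$ in the structure theorem for idempotent Schur multipliers, and in the Cohen--Host idempotent theorem for arbitrary locally compact groups. Finally, we show that a Boolean matrix of norm at most $\gamma$ has a constant submatrix of density $2^{-O(\gamma)}$, which closes the gap left by Balla, Hambardzumyan, and Tomon \cite{BHT} (see Theorem \ref{thm:rect}).
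\end{abstract}

\maketitle

\section{Introduction}

\subsection{Idempotents on groups}\label{sec:intro1}
An ``idempotent theorem" says that an integer-valued function which is small in some analytic norm can be assembled from a few algebraic pieces. The classical setting is the \textbf{Fourier--Stieltjes algebra} $B(G)$ of a locally compact group $G$. Its elements are the functions $f(g)=\ip{\pi(g)v}{u}$, where $\pi$ is a strongly continuous unitary representation, and $\|f\|_{B(G)}$ is the infimum of $|u||v|$ over all such expressions. The indicator function of a coset of an open subgroup has norm $1$. Cohen \cite{Cohen} (for abelian $G$) and Host \cite{Host} (in general) proved that every integer-valued $f\in B(G)$ is a finite signed sum of such functions.

Suppose now that $\|f\|_{B(G)}\leq\gamma$. Green and Sanders \cite{GS} showed that $\exp(\exp(O(\gamma^4)))$ cosets suffice if $G$ is abelian, and Sanders \cite{SanAb} reduced this to $\exp(\gamma^{4+o(1)})$ for finite abelian groups. For arbitrary finite groups, Sanders obtained a bound of tower type \cite{SanNA} and later a triply exponential one \cite{SanCDT}. The best bound that we know of for such groups is the following.

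\begin{theorem}[Carenini; see {\cite[Theorem 4.1]{BGHJN}}]\label{thm:Car}
Suppose $G$ is a finite group and $f\colon G\to\Z$ satisfies $\|f\|_{B(G)}\leq\gamma$. Then $f$ is a signed sum of $\exp(O(\gamma^4))$ indicator functions of left cosets of $O(\gamma^2)$ subgroups.
\end{theorem}

As reported in \cite{BGHJN}, Carenini's method also recovers the theorem of Cohen and Host.

\subsection{Idempotent Schur multipliers}\label{sec:intro2}
The same question makes sense without a group. By a \emph{matrix} we mean a function $F\colon X\times Y\to\R$, where $X$ and $Y$ are nonempty sets. It is \emph{Boolean} if its values lie in $\{0,1\}$. The \textbf{factorization norm} $\fn{F}$ is the infimum of $\sup_x|u_x|\sup_y|v_y|$ over all ways of writing $F(x,y)=\ip{u_x}{v_y}$ with vectors in a Hilbert space. This is also the norm of $F$ as a Schur multiplier, and so Boolean matrices of finite norm are the idempotent Schur multipliers.

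The role of cosets is played by \textbf{blocky} matrices. These are the indicator functions of sets $\{(x,y):a(x)=b(y)\}$, where $a$ and $b$ are arbitrary functions on $X$ and $Y$. Let $\block(F)$ be the least number of terms in an expression of $F$ as a signed sum of blocky matrices. Katavolos and Paulsen \cite{KP} asked whether this number is finite for every idempotent Schur multiplier. After partial results of Goh and Hatami \cite{GH}, the question was recently answered.

\begin{theorem}[Beke, Goh, Hatami, Jaffe, \& Naylor \cite{BGHJN}]\label{thm:BGHJN}
Suppose $F$ is an integer matrix with $\fn{F}\leq\gamma$. Then $\block(F)\leq 2^{O(\gamma^4)}$.
\end{theorem}

The first version of this theorem had exponent $6$, and the exponent $4$ was first obtained by Carenini.

\subsection{Constant submatrices}\label{sec:intro3}
A weaker kind of structure is a single large submatrix on which $F$ is constant. If $X$ and $Y$ are finite, we call a submatrix $X'\times Y'$ \textbf{$\delta$-large} if $|X'|\geq\delta|X|$ and $|Y'|\geq\delta|Y|$. The next result confirmed a conjecture of Hambardzumyan, Hatami, and Hatami \cite{HHH}.

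\begin{theorem}[Balla, Hambardzumyan, \& Tomon \cite{BHT}]\label{thm:BHT}
Fix $\gamma\geq 3$.
\begin{enumerate}[$(a)$]
\item Every finite Boolean matrix $F$ with $\fn{F}\leq\gamma$ has a $2^{-O(\gamma^3)}$-large constant submatrix.
\item Some such matrix has no $\delta$-large constant submatrix with $\delta>2^{-\gamma+3}$.
\end{enumerate}
\end{theorem}

\section{Main results}

\subsection{Equality protocols}\label{sec:results}
Theorem \ref{thm:BGHJN} has an equivalent qualitative form in communication complexity. An \textbf{equality protocol} on $X\times Y$ is a finite rooted binary tree in which each leaf is labeled by an integer, and each internal node by a query ``$a(x)=b(y)$?", for some functions $a$ on $X$ and $b$ on $Y$. The answers to the queries lead each pair $(x,y)$ to a leaf, and the protocol \textbf{computes} $F$ if the label of this leaf is always $F(x,y)$. Let $\eq(F)$ be the least depth of a protocol computing $F$. This is the deterministic communication complexity of $F$ with an equality oracle, often written $\mathrm{D}^{\mathrm{EQ}}(F)$.

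For Boolean $F$ one has $\eq(F)\leq\block(F)\leq 3^{\eq(F)}$ and $\fn{F}\leq\block(F)$. So Theorem \ref{thm:BGHJN} shows that $\eq(F)$ is bounded if and only if $\fn{F}$ is bounded, as conjectured in \cite{HHH}. The bound it gives is $\eq(F)\leq 2^{O(\gamma^4)}$, which leaves the problem of finding the true dependence on $\gamma$. We solve this problem up to a logarithmic factor.

\begin{theorem}[main result]\label{thm:main}
Fix $\gamma\geq 2$.
\begin{enumerate}[$(i)$]
\item If $F$ is an integer matrix with $\fn{F}\leq\gamma$, then $\eq(F)\leq O(\gamma^2\log^2\gamma)$.
\item There is a finite Boolean matrix $F$ with $\fn{F}\leq\gamma$ and $\eq(F)\geq\lfloor\gamma^2\rfloor$.
\end{enumerate}
\end{theorem}

The content is in part $(i)$, and the simple example for $(ii)$ may well be folklore. For comparison, a Boolean matrix of norm $\gamma$ has a public-coin randomized protocol of cost $O(\gamma^2)$ \cite{LS}. Part $(i)$ says that equality queries can replace the randomness at nearly the same cost. It also improves Theorem \ref{thm:BGHJN}.

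\begin{corollary}\label{cor:block}
Suppose $\gamma\geq 2$ and $F$ is an integer matrix with $\fn{F}\leq\gamma$. Then $\block(F)\leq 2^{O(\gamma^2\log^2\gamma)}$.
\end{corollary}

The proof respects symmetries, and so it improves Theorem \ref{thm:Car} as well.

\begin{theorem}\label{thm:group}
Suppose $\gamma\geq 2$, $G$ is a locally compact group, and $f\colon G\to\Z$ satisfies $\|f\|_{B(G)}\leq\gamma$. Then $f$ is a signed sum of $\exp(O(\gamma^2\log^2\gamma))$ indicator functions of left cosets of $O(\gamma^2)$ open subgroups.
\end{theorem}

Our last result shows that part $(b)$ of Theorem \ref{thm:BHT} has the correct order.

\begin{theorem}\label{thm:rect}
Suppose $\gamma\geq 1$ and $F$ is a finite Boolean matrix with $\fn{F}\leq\gamma$. Then $F$ has a $2^{-O(\gamma)}$-large constant submatrix.
\end{theorem}

A Boolean matrix of rank $r$ has norm at most $\sqrt r$ \cite{LS}. So Theorem \ref{thm:rect} contains the bound $2^{-O(\sqrt r)}$ of Sudakov and Tomon \cite{ST}, which refined work of Lovett \cite{Lov} on the log-rank conjecture. For matrices of the form $f(x+y)$ on $\mathbb{F}_2^n$, the theorem is due to Tsang, Wong, Xie, and Zhang \cite{TWXZ}.

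\subsection{Sketch of the proofs}\label{sec:sketch}
Conant and Pillay \cite{CP} study a subset $A$ of a group, with bounded VC-dimension, by means of a \emph{wide type} $p$. Such a type is large in measure and decides every translate of $A$. The set of translates that $p$ accepts, which model theorists call the \emph{definition} of $p$, is no more complicated than $A$ itself \cite[Sections 6 and 7.6]{CP}. The algebraic structure then comes from a stabilizer \cite[Section 5]{CP}. Boolean matrices of bounded norm have bounded VC-dimension, and our argument loosely resembles theirs, with the norm as the measure of complexity. No model theory will be needed.

Write $F(x,y)=\ip{u_x}{v_y}$ with $|u_x|\leq 1$ and $|v_y|\leq\gamma$. Our substitute for a wide type is a large set $S$ of column vectors on which every row is almost constant. Its definition $d_S$ records the majority value of each row. If some row has many nonzero entries in distinct columns, then we find such a set among those columns, and write one of its members as $d_S$ plus a remainder. Were $d_S$ given by the mean $\bar v$ of $S$, the squared norms of the two pieces would add up to at most $\gamma^2$, and we could argue by induction. The process stops at matrices with few nonzero entries in each row and column or, for groups, at functions supported on few cosets of their stabilizer.

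Splitting off an average in this way goes back to Green and Sanders \cite{GS}. It was adapted to matrices in \cite{GH,BGHJN}, and applied equivariantly by Carenini. Our Lemma \ref{lem:split} is modeled on \cite[Lemma 2.1]{BGHJN}. In these arguments $\bar v$ stands in for $d_S$, and so the pieces are only close to being integer-valued. The error is multiplied by a constant in each of about $\gamma^2$ rounds, and so it must start at $\epsilon=2^{-\Omega(\gamma^2)}$. A type with error $\epsilon$ has density about $\epsilon^{\gamma^2}$, and this accounts for the exponent $4$.

The main new ingredient is Theorem \ref{thm:def}, which removes the error altogether. It says that, already for $\epsilon=\exp(-O(\log^2\gamma))$, the difference $d_S(u)-\ip{u}{\bar v}$ is \emph{exactly} a power series in $u$ with very small Hilbert--Schmidt coefficients. After adjoining tensor powers to the Hilbert space, we can therefore represent $d_S$ by a vector barely longer than $\bar v$. The proof uses integrality to trade a rare event for two independent copies of it. After $O(\log\gamma)$ such trades the event is so rare that crude interpolation suffices.

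Theorem \ref{thm:rect} is proved separately in Section \ref{sec:rect}. There we choose a pair of wide measures, one on the rows and one on the columns, and show that together they decide $F$ with no error.

\subsection{A note on bounds}
We do not know whether the factor $\log^2\gamma$ in Theorem \ref{thm:main} is necessary. We also do not claim that the exponent $2$ is optimal in Corollary \ref{cor:block}, or for the number of cosets in Theorem \ref{thm:group}. Arithmetic progressions require $\exp(\Omega(\gamma))$ cosets, and Sanders \cite{SanCDT} suggests that they may be the worst case. The number of subgroups in Theorem \ref{thm:group} is optimal, by an example of Naylor reported in \cite{SanCDT}. Finally, Theorems \ref{thm:Car} and \ref{thm:BGHJN} extend to functions that are sufficiently close to integer-valued, whereas we treat only exact integers.

\section{Combinatorial preliminaries}

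\subsection{Notation and terminology}
Logarithms are natural, and implied constants are absolute. Random variables take finitely many values. From now on Hilbert spaces are real. We use $E$ for such a space and $\B$ for its closed unit ball. Note that $|F(x,y)|\leq\fn{F}$, and so an integer matrix of norm less than $1$ is zero. The norm does not increase under transposition or passing to a submatrix, and for finite matrices the infimum defining it is attained.

\subsection{Protocols}
We describe protocols in terms of two players, holding $x$ and $y$. A player can announce a bit using one query, in which the other player's function is constant. Repeating rows or columns does not change $\eq(F)$, and $\eq(F_1+F_2)\leq\eq(F_1)+\eq(F_2)$. The next lemma is a standard coloring argument.

\begin{lemma}\label{lem:degree}
Suppose $\gamma,\Delta\geq 2$ are integers, and $F$ is a finite integer matrix with entries in $[-\gamma,\gamma]$ and at most $\Delta$ nonzero entries in each row and column. Then $\eq(F)\leq O(\log\Delta+\log\gamma)$.
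\end{lemma}
\begin{proof}
Consider the bipartite graph of nonzero entries. Greedily color each side with $\Delta^2$ colors, so that vertices with a common neighbor have different colors. The players announce their colors. Now $x$ has at most one neighbor with the color of $y$, and one query decides whether this neighbor is $y$. If not, then $F(x,y)=0$. If so, then the first player knows $F(x,y)$ and announces it.
\end{proof}

\subsection{Traces and approximate types}
Given a finite nonempty set $S\seq E$, define
\[
U(S)=\{u\in\B:\ip{u}{v}\in\Z\text{ for all }v\in S\}.
\]
The \textbf{trace} of $u\in U(S)$ is the tuple $(\ip{u}{v})_{v\in S}$. The following consequence of the perceptron algorithm plays the role of the Sauer--Shelah lemma.

\begin{lemma}\label{lem:traces}
Suppose $\gamma\geq 1$ and $|v|\leq\gamma$ for all $v\in S$. Then the elements of $U(S)$ have at most $(2|S|+1)^{4\gamma^2}$ distinct traces.
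\end{lemma}
\begin{proof}
Fix $u\in U(S)$ and start with $w=0$. As long as some $v\in S$ satisfies $|\ip{u-w}{v}|\geq\frac12$, add $\pm v/(2\gamma^2)$ to $w$, using the sign of $\ip{u-w}{v}$. Each step decreases $|u-w|^2$ by at least $1/(4\gamma^2)$, and so there are at most $4\gamma^2$ steps. The final $w$ determines the trace of $u$ by rounding.
\end{proof}

\begin{definition}
Fix $\kappa\geq 2$. A finite nonempty set $S\seq E$ is a \textbf{$\kappa$-type} if
\[
\E\exp\big(\kappa\ip{u}{v-v'}^2\big)\leq 2\quad\text{for all }u\in U(S),
\]
where $v$ and $v'$ are independent and uniform in $S$. In this case $\ip{u}{v}\neq\ip{u}{v'}$ with probability at most $1/(e^\kappa-1)<\frac14$. So there is a unique integer $d_S(u)$ such that $\ip{u}{v}=d_S(u)$ with probability greater than $\frac34$. We call $d_S\colon U(S)\to\Z$ the \textbf{definition} of $S$.
\end{definition}

Next we show that wide types exist. The use of the nearest point of a convex hull is taken from \cite[Section 5]{BGHJN}. We need the Gaussian tails that it provides.

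\begin{lemma}\label{lem:wide}
Suppose $\kappa\geq 2$, and $V\seq E$ is finite and nonempty with $|v|^2\leq m$ for all $v\in V$. Then there is a $\kappa$-type $S\seq V$ with $|S|\geq e^{-8\kappa m}|V|$.
\end{lemma}
\begin{proof}
For nonempty $S\seq V$, let $z_S$ be the point of least norm in the convex hull of $S$. Choose $S$ maximizing $\log|S|+8\kappa|z_S|^2$. Comparing with $V$ gives the bound on $|S|$.

Fix $u\in\B$ and $t>0$, and let $S'=\{v\in S:\ip{u}{v-z_S}\geq t\}$. If $S'\neq\emptyset$ then $z_{S'}$ lies in the convex hull of $S$, and so
\[
|z_{S'}|^2\geq|z_S|^2+|z_{S'}-z_S|^2\geq |z_S|^2+t^2.
\]
Thus $|S'|\leq e^{-8\kappa t^2}|S|$ by maximality. Applying this to $\pm u$ with $t=\sqrt w/2$, we see that $\ip{u}{v-v'}^2\geq w$ with probability at most $4e^{-2\kappa w}$. If $u\in U(S)$ then $\ip{u}{v-v'}^2$ is an integer, and so $\E\exp(\kappa\ip{u}{v-v'}^2)\leq 1+4\sum_{w\geq 1}e^{-\kappa w}\leq 2$.
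\end{proof}

\section{Analytic preliminaries}

\subsection{A Hilbert algebra of functions}
For $|s|\leq 1$, set
\[
K(s)=\tfrac12-\sqrt{(1-s)/8}=\sum_{k\geq 0}c_ks^k.
\]
The coefficients $c_k$ are positive with sum $\frac12$, and
\begin{equation}\label{eq:kernel}
K(s)=\tfrac18+\tfrac18s+K(s)^2.
\end{equation}
Let $\cF=\bigoplus_{k\geq 0}E^{\otimes k}$, where sums and tensor products are those of Hilbert spaces. Define $\Phi\colon\B\to\cF$ by $\Phi(u)=(\sqrt{c_k}\,u^{\otimes k})_{k\geq 0}$. Then $\ip{\Phi(u)}{\Phi(u')}=K(\ip{u}{u'})$, and so $\|\Phi(u)\|\leq 1$.

For the rest of this section, fix a finite nonempty set $S\seq E$, and let $\cH_S\seq\cF$ be the closed span of $\Phi(U(S))$. An element $f\in\cH_S$ is determined by the function $u\mapsto\ip{\Phi(u)}{f}$ on $U(S)$, and we identify the two. In particular, products are pointwise.

\begin{lemma}\label{lem:algebra}
$~$
\begin{enumerate}[$(a)$]
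\item If $a\in\R$ and $v\in E$, then $u\mapsto a+\ip{u}{v}$ lies in $\cH_S$ and has norm at most $3(|a|+|v|)$.
\item $\cH_S$ is closed under products, and there is a linear map $\Theta\colon\cH_S\to\cH_S\otimes\cH_S$ of norm at most $1$ such that $\ip{fg}{\xi}=\ip{f\otimes g}{\Theta\xi}$ for all $f,g,\xi\in\cH_S$. In particular, $\|fg\|\leq\|f\|\|g\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:kernel}, the map $\Phi(u)\mapsto(1/\sqrt8,\,u/\sqrt8,\,\Phi(u)\otimes\Phi(u))$ preserves inner products. So it extends to an isometry $J\colon\cH_S\to\R\oplus E\oplus(\cH_S\otimes\cH_S)$. The function in $(a)$ is $J^*(\sqrt8a,\sqrt8v,0)$. We also have $fg=J^*(0,0,f\otimes g)$, and so we can take $\Theta$ to be the third component of $J$.
\end{proof}

\subsection{Random elements}

\begin{definition}
Given a random element $P$ of $\cH_S$, let $[P]$ be the largest value of $\|P\|$, and set
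\[
\sigma(P)=\sup_{\|\xi\|\leq 1}\big(\E\ip{P}{\xi}^2\big)^{1/2}=\sup_{\E\phi^2\leq 1}\|\E(\phi P)\|,
\]
where $\xi$ ranges over $\cH_S$ and $\phi$ over real random variables.
\end{definition}

Both suprema equal $\sup_{\xi,\phi}\E(\phi\ip{P}{\xi})$. Note that $\sigma$ is a seminorm, that $\sigma(P)$ depends only on the distribution of $P$, and that $\|\E P\|\leq\sigma(P)$. Part $(b)$ of the next lemma is the decoupling inequality behind Theorem \ref{thm:def}.

\begin{lemma}\label{lem:decouple}
Let $P$ and $Q$ be random elements of $\cH_S$ on a common probability space, and let $Q'$ be a copy of $Q$ which is independent of $P$.
\begin{enumerate}[$(a)$]
\item $\sigma(PQ)\leq[P]\,\sigma(Q)$.
\item $\sigma(PQ)^2\leq 2[P][Q]\,\sigma(PQ')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By homogeneity we may assume $[P]=[Q]=1$. Choose orthonormal bases $(e_i)$ and $(f_j)$ of $\cH_S$ which diagonalize the finite rank quadratic forms $\E\ip{P}{\cdot}^2$ and $\E\ip{Q}{\cdot}^2$, with eigenvalues $(\mu_i)$ and $(\lambda_j)$, respectively. For any $Z=\sum_{i,j} Z_{ij}e_i\otimes f_j$, the Cauchy--Schwarz inequality in $i$ gives
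\begin{equation}\label{eq:oneside}
\E\ip{P\otimes Q}{Z}^2\leq\E\sum_i\Big(\sum_jZ_{ij}\ip{Q}{f_j}\Big)^2=\sum_{i,j}Z_{ij}^2\lambda_j.
\end{equation}
The same bound holds with $\mu_i$ in place of $\lambda_j$.

Now fix $\|\xi\|\leq 1$ and let $Z=\Theta\xi$, so that $\ip{PQ}{\xi}=\ip{P\otimes Q}{Z}$ and $\sum Z_{ij}^2\leq 1$. Since $\lambda_j\leq\sigma(Q)^2$, part $(a)$ follows from \eqref{eq:oneside}. For $(b)$, write $Z=Z'+Z''$, where $Z'$ consists of the terms with $\lambda_j\leq\mu_i$. Apply \eqref{eq:oneside} to $Z'$, and the symmetric bound to $Z''$. This yields
\[
\E\ip{PQ}{\xi}^2\leq 2\sum_{i,j}Z_{ij}^2\min\{\mu_i,\lambda_j\}\leq 2\sum_{i,j}Z_{ij}^2\sqrt{\mu_i\lambda_j}\leq 2\Big(\sum_{i,j}Z_{ij}^2\mu_i\lambda_j\Big)^{1/2}.
\]
By independence, the last sum is $\E\ip{P\otimes Q'}{Z}^2=\E\ip{PQ'}{\xi}^2\leq\sigma(PQ')^2$.
\end{proof}

\subsection{Interpolation}
Call a function on $U(S)$ a \textbf{trace function} if its value at $u$ depends only on the trace of $u$. The next estimate is very wasteful, but it does not depend on the dimension of $E$.

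\begin{lemma}\label{lem:interp}
Suppose $\gamma\geq 1$ and $|v|\leq\gamma$ for all $v\in S$. Set $\Lambda=\exp(26\gamma^4\log^2(7|S|))$. Then every trace function $f$ lies in $\cH_S$, and $\|f\|\leq\Lambda\max_u|f(u)|$. Consequently, a random trace function $P$ satisfies
\[
\sigma(P)\leq\Lambda\max_{u\in U(S)}\big(\E P(u)^2\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of $S$, and set $T=\Pi(U(S))$ and $\ell=\log(7|S|)$. The trace of $u$ and the vector $\Pi u$ determine each other. So $\log(2|T|)\leq 5\gamma^2\ell$ by Lemma \ref{lem:traces}, and distinct $p,p'\in T$ satisfy $1/\gamma\leq|p-p'|\leq 2$. Let $(b_i)$ be an orthonormal basis of the span of $S$ and, for $p\in T$, define
\[
q_p(u)=1-\tfrac14|\Pi u-p|^2=1-\tfrac14|p|^2+\tfrac12\ip{u}{p}-\tfrac14\sum_i\ip{u}{b_i}^2.
\]
By Lemma \ref{lem:algebra}, $\|q_p\|\leq\frac92+\frac94|S|\leq e^\ell$. Set $k=\lceil 4\gamma^2\log(2|T|)\rceil\leq 21\gamma^4\ell$. Then $q_p(u)^k=1$ if $\Pi u=p$, and $0\leq q_p(u)^k\leq 1/(2|T|)$ otherwise. So the matrix $(q_p(p')^k)_{p',p\in T}$ is within $\frac12$ of the identity as an operator on $\ell^\infty(T)$. It follows that $f=\sum_pa_pq_p^k$ with $|a_p|\leq 2\max|f|$. Therefore $\|f\|\leq 2|T|e^{k\ell}\max|f|\leq\Lambda\max|f|$.

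For the last statement, apply this to $f=\E(\phi P)$ and use Cauchy--Schwarz.
\end{proof}

\section{The definability theorem}\label{sec:def}

Throughout this section, we fix an integer $\gamma\geq 10^7$ and set $\kappa=1000\log^2\gamma$. Note that $8\kappa+1\leq\gamma$.

\subsection{The definition of a type is close to its mean}

\begin{theorem}\label{thm:def}
Suppose $S\seq E$ is a $\kappa$-type such that $|S|\leq e^{\gamma^3}$ and $|v|\leq\gamma$ for all $v\in S$. Let $\bar v$ be the mean of $S$. Then the function $u\mapsto d_S(u)-\ip{u}{\bar v}$ has norm at most $1/(100\gamma)$ in $\cH_S$.
\end{theorem}
\begin{proof}
Let $k$ be least such that $2^k\geq\gamma^{11}$. Then $k\leq 17\log\gamma$, and the constant in Lemma \ref{lem:interp} satisfies $\Lambda\leq\exp(27\gamma^{10})\leq 2^{2^k}$. Set $L=\gamma^{14}$ and
\[
\theta_j=3e^{-\kappa/2}(32L^2)^{k-j}\quad\text{for }0\leq j\leq k.
\]
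Since $32L^2\leq\gamma^{29}$ and $29\cdot 17=493$, we have $\theta_j\leq\theta_0\leq 3\exp(-7\log^2\gamma)\leq\gamma^{-5}$.

Let $v,v'$ be independent and uniform in $S$, and let $R$ be the random trace function $u\mapsto\ip{u}{v-v'}$. Then $[R]\leq 6\gamma$. Take independent copies $R_1,\ldots,R_{2^k}$ of $R$ and, for $1\leq n\leq 2^k$ and integers $w,b\geq 1$, define the random trace functions
\[
N_n=R_1^2+\ldots+R_n^2,\qquad I_{n,w}=\boldsymbol{1}_{\{N_n\geq w\}},\qquad B_{n,b}=\binom{N_n}{b}=\prod_{i<b}\frac{N_n-i}{i+1}.
\]
Note that $N_n$ takes nonnegative integer values. By Lemma \ref{lem:algebra}, each factor in $B_{n,b}$ has norm at most $(36\gamma^2n+3i)/(i+1)\leq L$. So $[B_{n,b}]\leq L^b$. By inclusion-exclusion,
\begin{equation}\label{eq:IE}
I_{n,w}=\sum_{b\geq w}(-1)^{b-w}\binom{b-1}{w-1}B_{n,b}.
\end{equation}
This sum is finite, since $B_{n,b}=0$ for $b>4\gamma^2n$.
\medskip

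\noindent\textit{Claim:} If $0\leq j\leq k$, $n=2^j$, and $w\geq n$, then $\sigma(I_{n,w})\leq\theta_j^w$.

\noindent\textit{Proof:} We use downward induction on $j$. Suppose $j=k$. Since $S$ is a $\kappa$-type, Markov's inequality gives $\E I_{n,w}(u)\leq 2^ne^{-\kappa w}$ for all $u\in U(S)$. So Lemma \ref{lem:interp} yields $\sigma(I_{n,w})\leq 2^{3n/2}e^{-\kappa w/2}\leq\theta_k^w$.

Now suppose $j<k$, and write $\theta=\theta_{j+1}$. Fix $b,c\geq n$, and let $B'=\binom{N_{2n}-N_n}{c}$. This is a copy of $B_{n,c}$ which is independent of $B_{n,b}$. The product $B_{n,b}B'$ vanishes wherever $N_{2n}<b+c$, and so $B_{n,b}B'=B_{n,b}B'I_{2n,b+c}$. Since $b+c\geq 2n$, Lemma \ref{lem:decouple}$(a)$ and the induction hypothesis give $\sigma(B_{n,b}B')\leq(L\theta)^{b+c}$. So, by Lemma \ref{lem:decouple}$(b)$,
\[
\sigma(B_{n,b}B_{n,c})\leq\sqrt2\,(L\sqrt\theta)^{b+c}.
\]
Next we use $I_{n,w}=I_{n,w}^2$, and expand both factors using \eqref{eq:IE}. The coefficient of $B_{n,b}$ has absolute value at most $2^b$. Also $2L\sqrt\theta\leq\frac12$, since $32L^2\theta=\theta_j\leq 1$. Therefore
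\[
\sigma(I_{n,w})\leq\sqrt2\,\Big(\sum_{b\geq w}(2L\sqrt\theta)^b\Big)^2\leq 4\sqrt2\,(4L^2\theta)^w\leq\theta_j^w,
\]
as required.\claim
\medskip

Given $t\in\R$, let $C_t=1-\cos(tR)$. Then
\[
C_t=\sum_{w\geq 1}\big(\cos(t\sqrt{w-1})-\cos(t\sqrt w)\big)\boldsymbol{1}_{\{R^2\geq w\}},
\]
and so the case $j=0$ of the claim gives $\sigma(C_t)\leq 2\sum_{w\geq 1}\theta_0^w\leq 4\gamma^{-5}$. Let $P$ be the random function $u\mapsto\ip{u}{v-\bar v}$, where $v$ is the same as in $R$. Then $\E P=0$ and $[P]\leq 6\gamma$. Define $a_t=\E C_t$ and $b_t=\E(PC_t)$. We have $\|a_t\|\leq\frac12$ and, by Lemma \ref{lem:decouple}$(a)$, $\|b_t\|\leq 24\gamma^{-4}$. Summing a geometric series in $\cH_S$, we obtain
\begin{equation}\label{eq:ratio}
\big\|b_t/(1-a_t)\big\|\leq 48\gamma^{-4}\leq 1/(100\gamma).
\end{equation}

It remains to express $d_S$ in terms of $a_t$ and $b_t$. Fix $u\in U(S)$ and set $\varphi(t)=\E e^{it\ip{u}{v}}$. This function has period $2\pi$, and $|e^{-itd_S(u)}\varphi(t)-1|\leq\frac12$ by the choice of $d_S(u)$. So $\varphi$ winds exactly $d_S(u)$ times around the origin, and
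\[
d_S(u)-\ip{u}{\bar v}=\frac{1}{2\pi}\int_0^{2\pi}\Big(\frac{\varphi'(t)}{i\varphi(t)}-\ip{u}{\bar v}\Big)dt=\frac1{2\pi}\int_0^{2\pi}\frac{\E\big(P(u)e^{itR(u)}\big)}{|\varphi(t)|^2}\,dt.
\]
The denominator is $1-a_t(u)$ and, since $\E P=0$, the real part of the numerator is $-b_t(u)$. Thus $d_S-\ip{\cdot}{\bar v}$ is the average over $t$ of the functions $-b_t/(1-a_t)$. These lie in the finite-dimensional space of trace functions, and so the theorem follows from \eqref{eq:ratio}.
\end{proof}

\subsection{Splitting without error}
Set $\tau=1/(128\gamma^2)$, and define $\Psi\colon\B\to E\oplus\cF$ by
\[
\Psi(u)=\big(\sqrt{1-\tau}\,u,\ \sqrt\tau\,\Phi(u)\big).
\]
Then $|\Psi(u)|\leq 1$. It will be important that $\Psi$ depends only on $E$ and $\gamma$. Given $n\geq 1$, set $\Delta(n)=4\lceil e^{\kappa n/4}\rceil$.

\begin{lemma}\label{lem:split}
Fix an integer $1\leq n\leq 32\gamma^2$. Suppose $U\seq\B$ and $V\seq E$ satisfy the following properties.
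\begin{enumerate}[$(i)$]
\item $|v|^2\leq n/32$ and $\ip{u}{v}\in\Z$ for all $u\in U$ and $v\in V$.
\item Distinct elements $v\in V$ give distinct functions $\ip{\cdot}{v}$ on $U$.
\item There is $u_0\in U$ such that $\ip{u_0}{v}\neq 0$ for at least $\Delta(n)$ elements $v\in V$.
\end{enumerate}
Then there are $v_0\in V$, integers $n_1,n_2\geq 9$ with $n_1+n_2\leq n+3$, and $\zeta_1,\zeta_2\in E\oplus\cF$ with $|\zeta_i|^2\leq n_i/32$, such that for all $u\in U$,
\[
\ip{u}{v_0}=\ip{\Psi(u)}{\zeta_1}+\ip{\Psi(u)}{\zeta_2},
\]
and both terms on the right are integers.
\end{lemma}
\begin{proof}
Choose $\Delta(n)/2$ elements $v\in V$ for which the numbers $\ip{u_0}{v}$ are nonzero and have the same sign. By Lemma \ref{lem:wide}, they contain a $\kappa$-type $S$ with $|S|\geq 2$. Note that $|S|\leq 4e^{8\kappa\gamma^2}\leq e^{\gamma^3}$ and $U\seq U(S)$. Let $\bar v$ be the mean of $S$. By Theorem \ref{thm:def}, there is $\xi\in\cF$ with $\|\xi\|\leq 1/(100\gamma)$ such that $d_S(u)=\ip{u}{\bar v}+\ip{\Phi(u)}{\xi}$ for all $u\in U$.

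We have $|\bar v|\geq|\ip{u_0}{\bar v}|\geq 1$. By $(i)$ and $(ii)$, distinct elements of $S$ are at distance at least $1$. So, for independent uniform $v,v'\in S$,
\[
\tfrac14\leq\tfrac12\E|v-v'|^2=\E|v-\bar v|^2\leq\tfrac{n}{32}-|\bar v|^2.
\]
Thus $a:=32|\bar v|^2$ lies in $[32,n-8]$, and there is $v_0\in S$ with $32|v_0-\bar v|^2\leq n-a$. Set $n_1=\lceil a\rceil+1$ and $n_2=\lceil n-a\rceil+1$. Then $n_1,n_2\geq 9$ and $n_1+n_2\leq n+3$. Define
\[
\zeta_1=\Big(\frac{\bar v}{\sqrt{1-\tau}},\frac{\xi}{\sqrt\tau}\Big)\quad\text{and}\quad\zeta_2=\Big(\frac{v_0-\bar v}{\sqrt{1-\tau}},-\frac{\xi}{\sqrt\tau}\Big).
\]
For $u\in U$, we have $\ip{\Psi(u)}{\zeta_1}=d_S(u)$ and $\ip{\Psi(u)}{\zeta_2}=\ip{u}{v_0}-d_S(u)$. Finally, if $|w|\leq\gamma$ then
\[
\frac{|w|^2}{1-\tau}+\frac{\|\xi\|^2}{\tau}\leq|w|^2+2\tau\gamma^2+\frac{128}{10^4}\leq|w|^2+\frac1{32}.
\]
Applying this to $\bar v$ and $v_0-\bar v$ gives $|\zeta_i|^2\leq n_i/32$.
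\end{proof}

\begin{remark}\label{rem:count}
In the conclusion of the lemma we have $n_1,n_2<n$ and $(n_1-4)+(n_2-4)\leq(n-4)-1$.
\end{remark}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}$(i)$}
After increasing $\gamma$ by at most a constant factor, we may assume that it is an integer and $\gamma\geq 10^7$. Let $\kappa$ and $\Delta(n)$ be as in Section \ref{sec:def}, and let $C$ be a large absolute constant. We show by induction on $n$, for $5\leq n\leq 32\gamma^2$, that every finite integer matrix $F$ with $\fn{F}^2\leq n/32$ satisfies
\[
\eq(F)\leq C\kappa(n-4).
\]
If $n<32$ then $F=0$, so assume $n\geq 32$. We may also assume that the columns of $F$ are distinct. Write $F(x,y)=\ip{u_x}{v_y}$ with $|u_x|\leq 1$ and $|v_y|^2\leq n/32$.

As long as some row has at least $\Delta(n)$ nonzero entries in the remaining columns, apply Lemma \ref{lem:split} to $U=\{u_x:x\in X\}$ and the vectors of those columns. Remove the column corresponding to $v_0$, and label it by the pair $(n_1,n_2)$. Let $Y_0$ be the set of columns that are never removed. The map $\Psi$ is the same in every application of the lemma. Hence the submatrix formed by the columns with a given label $(n_1,n_2)$ can be written as $F_1+F_2$, where $F_i$ is an integer matrix with $\fn{F_i}^2\leq n_i/32$.

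Now restrict $F$ to $X\times Y_0$, identify repeated rows, and carry out the same procedure on the transpose. This labels some of the rows, and the rows with a given label again form a matrix $F_1+F_2$ as above. If $X_0$ is the set of unlabeled rows, then $X_0\times Y_0$ has fewer than $\Delta(n)$ nonzero entries in each row and column.

The protocol is as follows. The second player announces the label of $y$, or that there is none. In the latter case, the first player replaces $x$ by its representative among the identified rows, and does the same. This takes $O(\log\gamma)$ queries. If a label $(n_1,n_2)$ was announced, then the players compute $F_1$ and $F_2$. By induction and Remark \ref{rem:count}, the total cost is at most $O(\log\gamma)+C\kappa(n-5)$. Otherwise they use Lemma \ref{lem:degree}, and the total cost is $O(\log\gamma+\kappa n)$. If $C$ is large enough then both quantities are at most $C\kappa(n-4)$. This completes the induction, and the case $n=32\gamma^2$ proves the theorem for finite matrices.

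Finally, suppose $F$ is infinite. Each finite submatrix has a protocol on the complete binary tree of a fixed depth $O(\gamma^2\log^2\gamma)$, with leaf labels in $[-\gamma,\gamma]$. Fix an ultrafilter on the set of finite submatrices such that each entry of $F$ lies in almost all of them. Then almost all of the protocols have the same leaf labels. Taking the ultraproduct of the functions $a$ and $b$ at each node gives a protocol for $F$.\qed

\subsection{Proof of Theorem \ref{thm:main}$(ii)$}
Set $d=\lfloor\gamma^2\rfloor$. Let $Y$ be a sufficiently large finite set, let $X$ be the set of its $d$-element subsets, and let $F$ be the indicator function of the relation $y\in x$. Using characteristic vectors, we see that $\fn{F}\leq\sqrt d\leq\gamma$.

Suppose a protocol of depth less than $d$ computes $F$. It contains fewer than $2^d$ queries. Any function on a set of size $k^2$ is constant or injective on some subset of size $k$. So there is $Y'\seq Y$ of size $2d$ such that, for every query ``$a(x)=b(y)$?", the function $b$ is constant or injective on $Y'$. Fix $x\in X$ with $x\seq Y'$, and walk down the tree. If $b$ is constant on $Y'$, then follow the answer common to all $y\in Y'$. Otherwise follow the answer ``no", which is correct for all but at most one $y\in Y'$. The resulting leaf is reached by $(x,y)$ for all but at most $d-1$ elements $y\in Y'$. So it is reached with some $y\in x$ and with some $y\notin x$, which is a contradiction.\qed

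\subsection{Proof of Corollary \ref{cor:block}}
Fix a protocol for $F$ of depth $k=\eq(F)$. The indicator function of the set of pairs reaching a given leaf is an entrywise product of matrices $B$ or $1-B$, where each $B$ is blocky. Entrywise products of blocky matrices are blocky. So if the path to the leaf has $j$ negative answers, then this function is a signed sum of $2^j$ blocky matrices. The sum of $2^j$ over all leaves is at most $3^k$, and $|F(x,y)|\leq\gamma$. Thus $\block(F)\leq\gamma3^k$, and we apply Theorem \ref{thm:main}$(i)$.\qed

\subsection{Proof of Theorem \ref{thm:group}}
We follow Carenini's deduction of Theorem \ref{thm:Car}, as presented in \cite[Section 4]{BGHJN}, using Lemma \ref{lem:split} in place of approximate splitting. We may assume that $\gamma\geq 10^7$ is an integer and $\|f\|_{B(G)}<\gamma$. Taking the real part of the inner product, we can write
\begin{equation}\label{eq:coeff}
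f(g)=\ip{u}{\pi(g)v},\qquad|u|\leq 1,\qquad|v|^2\leq n/32,
\end{equation}
where $n=32\gamma^2$ and $\pi$ is a strongly continuous orthogonal representation on a real Hilbert space $E$. Given an integer-valued function of this form, define the subgroup
\[
\Stab(f)=\{h\in G:f(gh)=f(g)\text{ for all }g\in G\}.
\]
It contains every $h$ with $|\pi(h)v-v|<1$, and so it is open. Call $f$ \emph{basic} if $|f|\leq\gamma$, $\Stab(f)$ is open, and $f$ is supported on fewer than $\Delta(32\gamma^2)$ left cosets of $\Stab(f)$. A basic function is a signed sum of $\exp(O(\gamma^2\log^2\gamma))$ indicator functions of left cosets of its stabilizer. So it suffices to show, by induction on $n$ for $5\leq n\leq 32\gamma^2$, that an integer-valued function as in \eqref{eq:coeff} is a sum of at most $n-4$ basic functions.

If $f$ is supported on fewer than $\Delta(n)$ left cosets of $\Stab(f)$, then it is basic. Otherwise, let $U=\pi(G)u$, and let $V$ consist of the vectors $\pi(y)v$, where $y$ ranges over a set of representatives for the left cosets of $\Stab(f)$. Since $\ip{\pi(x)u}{\pi(y)v}=f(x\inv y)$, the hypotheses of Lemma \ref{lem:split} hold with $u_0=u$. We obtain $v_0=\pi(y_0)v$, along with $n_1,n_2$ and $\zeta_1,\zeta_2$.

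The representation $\tilde\pi=\pi\oplus\bigoplus_{k\geq 0}\pi^{\otimes k}$ on $E\oplus\cF$ is strongly continuous and orthogonal, and $\Psi(\pi(x)u)=\tilde\pi(x)\Psi(u)$. Evaluating the conclusion of the lemma at $\pi(y_0g\inv)u$, we find that $f=f_1+f_2$, where
\[
f_i(g)=\ip{\Psi(u)}{\tilde\pi(g)\tilde\pi(y_0\inv)\zeta_i}\in\Z.
\]
So $f_i$ has the form \eqref{eq:coeff} with $n_i$ in place of $n$, and the result follows by induction and Remark \ref{rem:count}.\qed

\section{Constant submatrices}\label{sec:rect}

We now prove Theorem \ref{thm:rect}, independently of the previous sections. As in Lemma \ref{lem:wide}, we choose an extremal object by weighing size against a norm, but now on both sides of the matrix at once. The idea of using the identity $F^2=F$ to force a decrease in the norm comes from the argument for $\mathbb{F}_2^n$ in \cite{TWXZ}. The following special case of \cite[Lemma 4.4]{BHT} reduces the problem to sparse matrices.

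\begin{fact}\label{fact:sparse}
Suppose $\gamma\geq 1$ and $F$ is a finite Boolean matrix with $\fn{F}\leq\gamma$, in which at most half of the entries are $1$. Then $F$ has a $2^{-O(\gamma)}$-large submatrix in which the proportion of entries equal to $1$ is at most $\frac1{100}$.
\end{fact}

Since $\fn{1-F}\leq\fn{F}+1$, Theorem \ref{thm:rect} follows by applying this fact to $F$ or $1-F$, and then using the next result.

\begin{proposition}\label{prop:zero}
Suppose $\gamma\geq 1$ and $F$ is a finite Boolean matrix with $\fn{F}\leq\gamma$, in which the proportion of entries equal to $1$ is at most $\frac{1}{100}$. Then $F$ vanishes on an $e^{-40\gamma}$-large submatrix.
\end{proposition}
\begin{proof}
Given probability measures $\mu$ on $X$ and $\nu$ on $Y$, we write $\E$ and $\sd$ for the mean and standard deviation with respect to $\mu\times\nu$. Set
\[
r(x)=\E_yF(x,y),\qquad c(y)=\E_xF(x,y),\qquad p=\E F,
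\]
and $F^\circ(x,y)=F(x,y)-r(x)-c(y)+p$. Let $N(\mu,\nu)$ be the sum of the singular values of the matrix $\sqrt{\mu(x)\nu(y)}F^\circ(x,y)$. Suppose that, on $\supp\mu\times\supp\nu$, the matrix $F$ is the sum of $\ip{u_x}{v_y}$, a function of $x$, and a function of $y$. Then $F^\circ(x,y)=\ip{u_x-\E u}{v_y-\E v}$ there, and so
\begin{equation}\label{eq:N}
N(\mu,\nu)\leq\big(\E|u_x|^2\,\E|v_y|^2\big)^{1/2}\leq\tfrac12\big(\E|u_x|^2+\E|v_y|^2\big).
\end{equation}
In particular, $N(\mu,\nu)\leq\gamma$. Next, let $w(x)=|X|\mu(x)$ and define
\[
H(\mu)=\frac1{|X|}\sum_{x\in X}(1+w(x))\log(1+w(x))\geq\E\log(1+w)\geq\log\frac{|X|}{|\supp\mu|}.
\]
Define $H(\nu)$ in the same way. By compactness, we can fix $\mu$ and $\nu$ minimizing the continuous function
\[
W(\mu,\nu)=N(\mu,\nu)+200\gamma p+\tfrac1{10}\big(H(\mu)+H(\nu)\big).
\]
Comparing with the uniform measures gives $W(\mu,\nu)\leq 4\gamma$. So $p\leq\frac1{50}$, and $\supp\mu\times\supp\nu$ is $e^{-40\gamma}$-large. We will show that $F$ vanishes on this submatrix, and from now on $x$ and $y$ range over the two supports.

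Take a singular value decomposition $F^\circ(x,y)=\sum_is_i\phi_i(x)\chi_i(y)$, where $s_1\geq s_2\geq\ldots>0$, and $(\phi_i)$ and $(\chi_i)$ are orthonormal families with mean zero. Let $s=s_1$, or $s=0$ if the sum is empty. Set $u_x=(\sqrt{s_i}\phi_i(x))_i$ and $v_y=(\sqrt{s_i}\chi_i(y))_i$. Then $F^\circ(x,y)=\ip{u_x}{v_y}$, and both $\E u_xu_x^T$ and $\E v_yv_y^T$ equal the diagonal matrix $\Sigma$ with entries $s_i$. Writing $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, we have $s^2\leq\|\Sigma\|_{\HS}^2=\E(F^\circ)^2\leq\E F^2=p$. In particular, $s\leq 0.15$.
\medskip

\noindent\textit{Claim 1:} We have $r(x)\leq\frac1{50}$ for all $x$, and $\sd(\ip{Zu_x}{u_x})^2\leq 0.4s\|Z\|_{\HS}^2$ for every symmetric matrix $Z$. The same holds for $c(y)$ and $v_y$.

\noindent\textit{Proof:} Let $a$ be a function of $x$ with mean zero, and set $\mu_t=(1+ta)\mu$ for $t$ near $0$. Write $q(x)=\ip{Zu_x}{u_x}$. Applying \eqref{eq:N} to the vectors $e^{-tZ/2}u_x$ and $e^{tZ/2}v_y$, we obtain
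\begin{align*}
N(\mu_t,\nu)&\leq\tfrac12\E\big((1+ta)\ip{e^{-tZ}u_x}{u_x}\big)+\tfrac12\E\ip{e^{tZ}v_y}{v_y}\\
&=N(\mu,\nu)+\tfrac t2\E(a|u_x|^2)+\tfrac{t^2}2\big(\tr(Z^2\Sigma)-\E(aq)\big)+o(t^2).
\end{align*}
Moreover, $p$ changes by exactly $t\E(ar)$, and
\[
H(\mu_t)=H(\mu)+t\E\big(a\log(1+w)\big)+\tfrac{t^2}2\E\Big(a^2\frac{w}{1+w}\Big)+o(t^2).
\]
Since $W(\mu_t,\nu)\geq W(\mu,\nu)$, the resulting upper bound on $W(\mu_t,\nu)$ has linear coefficient zero and nonnegative quadratic coefficient.

As $a$ is arbitrary, the first condition says that
\[
\tfrac12|u_x|^2+200\gamma r(x)+\tfrac1{10}\log(1+w(x))
\]
does not depend on $x$. Its mean is at most $W(\mu,\nu)\leq 4\gamma$, and so $r(x)\leq\frac1{50}$. The second condition gives $\E(aq)\leq\tr(Z^2\Sigma)+\frac1{10}\E a^2$. Taking $a=5(q-\E q)$, we conclude that $\sd(q)^2\leq 0.4\tr(Z^2\Sigma)\leq 0.4s\|Z\|_{\HS}^2$. The argument for $\nu$ is symmetric.\claim
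\medskip

\noindent\textit{Claim 2:} $\rho:=\max\{\sd(r),\sd(c)\}\leq 0.14\sqrt s$.

\noindent\textit{Proof:} By symmetry, assume $\rho=\sd(r)$. Square the identity $F-r=F^\circ+(c-p)$ and average over $y$. Since $F$ is Boolean, this yields
\[
r(x)-r(x)^2=\ip{\Sigma u_x}{u_x}+2\E_y\big(F^\circ(x,y)(c(y)-p)\big)+\sd(c)^2.
\]
The function $t-t^2$ has derivative at least $0.96$ on $[0,\frac1{50}]$, and so the left side has standard deviation at least $0.96\rho$. By Claim 1, the first term on the right has standard deviation at most $\sqrt{0.4sp}\leq 0.09\sqrt s$. The second has standard deviation at most $2s\rho\leq 0.3\rho$. So $0.66\rho\leq 0.09\sqrt s$.\claim
\medskip

Toward a contradiction, suppose $s>0$, and write $\phi=\phi_1$ and $\chi=\chi_1$. Set $A=\E(\phi(x)u_xu_x^T)$ and $B=\E(\chi(y)v_yv_y^T)$. By Claim 1,
\[
\|A\|_{\HS}^2=\E\big(\phi(x)\ip{Au_x}{u_x}\big)\leq\sqrt{0.4s}\,\|A\|_{\HS},
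\]
and similarly for $B$. Therefore $\E(\phi\chi(F^\circ)^2)=\tr(AB)\leq 0.4s$. On the other hand, if $M=r+c-p$ then the entrywise identity $F^2=F$ becomes $(F^\circ)^2=F^\circ(1-2M)+M-M^2$. Multiply this by $\phi\chi$ and average. Terms depending on only one of $x$ and $y$ contribute nothing, and so the two claims give
\begin{align*}
\E\big(\phi\chi(F^\circ)^2\big)&=s-2s\big(\E(\phi^2r)+\E(\chi^2c)-p\big)-2\E(\phi r)\E(\chi c)\\
&\geq s-0.08s-2\rho^2\geq 0.88s.
\end{align*}
This is a contradiction. So $s=0$, and then $\rho=0$ by Claim 2. Thus $F$ takes the constant value $p$ on $\supp\mu\times\supp\nu$. Since $F$ is Boolean and $p<1$, this value is $0$.
\end{proof}

\begin{remark}
Theorem \ref{thm:rect} remains true if we only assume that the sum of the singular values of $F$ is at most $\gamma\sqrt{|X||Y|}$. Indeed, the singular value decomposition then gives a factorization in which $|u_x|^2$ and $|v_y|^2$ have average at most $\gamma$. So $F$ has a $\frac12$-large submatrix of factorization norm at most $2\gamma$.
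\end{remark}

\end{document}
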